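\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\e}{{\rm e}}
\renewcommand{\d}{\,{\rm d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\BMO}{{\rm BMO}^{-1}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bb}{{\bf b}}
\newcommand{\cc}{{\bf c}}
\newcommand{\hh}{{\bf h}}
\newcommand{\uu}{{\bf u}}
\newcommand{\vv}{{\bf v}}
\newcommand{\ww}{{\bf w}}
\newcommand{\zz}{{\bf z}}
\newcommand{\BB}{{\bf B}}
\newcommand{\JJ}{{\bf J}}
\newcommand{\UU}{{\bf U}}
\newcommand{\WW}{{\bf W}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cV}{{\cal V}}
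\newcommand{\cX}{{\cal X}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Long-time asymptotics of the Navier-Stokes equation with
homogeneous random data:\\ the final period of decay}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study three-dimensional viscous flows whose initial velocity is a
statistically homogeneous random field. For Gaussian data of small
amplitude $\epsilon$, we prove that the mean energy per unit volume of
every suitable weak solution is $O(1/t)$, uniformly in the size of the
periodic box, although such data contain eddies of arbitrarily large
Reynolds number. In the infinite volume limit we obtain the law $t^{-3/2}$
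of Saffman and the law $t^{-5/2}$ of Batchelor and Proudman, with their
constants, up to a remainder $\e^{-c/\epsilon^2}/t$. For small bounded data
which derive from a small potential with short-range dependence, the law
$t^{-5/2}$ holds without this remainder, and the rescaled velocity is
asymptotically Gaussian. We also show that Loitsyansky's integral is not
conserved. The main tool is a monotone functional which shows that regions
of large energy remain sparse, whether or not they develop singularities.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{intro}

In suitable units, the velocity $\uu(x,t)$ and the pressure $p(x,t)$ of an
unforced incompressible fluid in $\R^3$ obey the Navier-Stokes equation
\begin{equation}\label{NS}
 \partial_t\uu+(\uu\cdot\nabla)\uu=\Delta\uu-\nabla p\ ,\qquad \div\uu=0\ ,
\end{equation}
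which is preserved by the rescaling
\begin{equation}\label{scaling}
 \uu(x,t)\mapsto R\,\uu(Rx,R^2t)\ ,\qquad R>0\ .
\end{equation}

When the total energy $\int|\uu|^2\d x$ is finite, its decay is well
understood, see Wiegner \cite{Wi} and Miyakawa and Schonbek \cite{MS}. For
small localized vorticities, Th.~Gallay and C.E.~Wayne \cite{GW} obtained
the following picture. The energy behaves like $t^{-3/2}$, unless the three
components of the impulse vanish. The next term has energy of order
$t^{-5/2}$ and contains eight coefficients. Three of them are conserved, and
five involve the traceless part of $\iint\uu\otimes\uu\d x\d t$. Faster
decay occurs only on a manifold of codimension $11$.

The same two exponents have an older history in the theory of homogeneous
turbulence. There $\uu$ is a random field whose law is translation
invariant. Its total energy is infinite, and one asks for the behavior of
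$$
 E(t)=\E|\uu(x,t)|^2
$$
at small Reynolds number, in the so-called {\it final period of decay}. The
law $E(t)\sim t^{-5/2}$ was derived by discarding the nonlinearity, and was
compared with experiments by Batchelor and Townsend \cite{BT}. Its prefactor
is proportional to Loitsyansky's integral, which was first believed to be a
constant of motion. Proudman and Reid \cite{PR}, using a closure hypothesis,
and Batchelor and Proudman \cite{BP}, using formal expansions in time,
argued that the pressure destroys this invariance, and \cite{BP} concluded
that the exponent $5/2$ nevertheless survives. Saffman \cite{Sa}, following
Birkhoff \cite{Bi}, found a second class of flows, for which
$E(t)\sim t^{-3/2}$. We refer to \cite{Da} for an account of this theory,
and to \cite{RS} for recent simulations of decaying turbulence.

Much less has been proved. Homogeneous weak solutions were constructed by
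Vishik and Fursikov \cite{VF} and by Foias and Temam \cite{FT}, as limits of
periodic flows with large period, and Basson \cite{Ba} obtained solutions
which satisfy the local energy inequality. These constructions give
$E(t)\le E(0)$. If the data are almost surely small in $\BMO$, the theorem
of Koch and Tataru \cite{KT} gives $E(t)\le C/t$. In two dimensions there
are also results on the relaxation of bounded flows \cite{GS}. As far as we
know, neither of the two decay laws has been derived from \eqref{NS}. For
Gaussian data, which are the standard choice, it does not seem to be known
even that $E(t)\to0$.

The difficulty is that a homogeneous Gaussian field is unbounded, however
small its variance. Eddies of any prescribed Reynolds number occur with
positive density, so that neither singularities nor loss of uniqueness can
be excluded. An isolated eddy relaxes, by the arguments of Leray \cite{Le}.
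But here a strong eddy is surrounded by infinitely many others, and it might
grow by collecting their energy faster than it dissipates its own.

In this paper we show that this does not happen, and we derive the decay
laws. Let $\WW$ be an $\R^3$-valued white noise on $\R^3$. For $N\ge1$, let
$\WW^N$ be the periodic extension of its restriction to $[-N/2,N/2)^3$, and
set $\WW^\infty=\WW$. Given a real Schwartz function $\varphi$ and
$1<\gamma\le5/2$, we consider the data
\begin{equation}\label{data}
 \uu_0^N=\epsilon\,\rot\,(-\Delta)^{(2\gamma-5)/4}\,\varphi*\WW^N\ ,
\end{equation}
where the zero Fourier mode is omitted if $N<\infty$. If
$\hat\varphi(0)\ne0$, the energy spectrum behaves like $|k|^{2\gamma-1}$
near $k=0$. Saffman's case is $\gamma=3/2$, and that of Batchelor and
Proudman is $\gamma=5/2$. Let $E_N(t)$ be the mean energy density of
{\it any} suitable weak solution with these data. Our main result,
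Theorem~\ref{main}, states that for small $\epsilon$
\begin{equation}\label{res1}
 E_N(t)\le\frac{C}{1+t}\ ,\qquad t\ge0\ ,\quad N\ge1\ ,
\end{equation}
and that, for some $c,\nu>0$,
\begin{equation}\label{res2}
 \limsup_{N\to\infty}\Big|E_N(t)-\frac{\Lambda}{t^\gamma}\Big|\le
 \frac{C\epsilon^2}{t^{\gamma+\nu}}+\frac{\e^{-c/\epsilon^2}}{t}\ ,
 \qquad t\ge1\ .
\end{equation}
If $\gamma<5/2$, the constant $\Lambda$ is the one given by the heat
equation. If $\gamma=5/2$, then
\begin{equation}\label{res3}
 \Lambda=\frac1{(8\pi)^{3/2}}\Big(\frac32\,\epsilon^2\hat\varphi(0)^2
 +\frac7{40}\,\epsilon^4\int_{\R^3}(\varphi*\varphi)^2\d x\Big)
 +O(\epsilon^5)\ .
\end{equation}
The second term is created by the nonlinearity. It is positive even if
$\hat\varphi$ vanishes near the origin, in which case the heat flow decays
exponentially.

For small bounded data $\uu_0=\rot\ba$, where $\ba$ is small and has
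short-range dependence, Theorem~\ref{BPlaw} gives the exact limit
\begin{equation}\label{res4}
 \lim_{t\to\infty}t^{5/2}E(t)=\frac1{(8\pi)^{3/2}}
 \Big(\frac12\,\cV(\ba)+\frac3{20}\,\cV(\Sigma^\circ)\Big)\ .
\end{equation}
Here $\cV$ is the variance per unit volume, and $\Sigma^\circ$ is the
traceless part of $\int_0^\infty\uu\otimes\uu\d t$. The three components of
$\ba$ and the five components of $\Sigma^\circ$ are the counterparts of the
eight coefficients of Gallay and Wayne.

Two limitations should be kept in mind. The mean Reynolds number $\epsilon$
is small, so that nothing is claimed about fully developed turbulence.
Moreover, \eqref{res2} identifies the leading term for Gaussian data only up
to times which are exponentially large in $\epsilon^{-2}$. After that it is
an upper bound, see Remark~\ref{remainder}.

The proof compares $\uu$ with a small smooth solution, an idea which goes
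back to Calder\'on \cite{Ca}. The exceptional regions are then eliminated
along a rapidly growing sequence of scales, as in the theory of random media
\cite{BK}. The principal new ingredient is Proposition~\ref{monotone}.
Local and weighted energy estimates with fixed weights are known
\cite{LR,FL}, but they do not keep track of the sparseness of the
exceptional regions. We use instead a functional built from alternating
averages and truncations of the energy density. Its derivative is a weight
which depends on the solution, and which is automatically flat wherever the
energy flux may be large.

Section~\ref{cauchy} recalls the two classes of solutions that we use. Small
homogeneous flows are studied in Sections~\ref{first} and \ref{second}.
Section~\ref{sparse} contains a deterministic relaxation theorem for large
sparse perturbations, which is applied to Gaussian data in
Section~\ref{gauss}. The two estimates on which that theorem rests are
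proved in Appendices~\ref{appA} and \ref{appB}.

\medskip\noindent{\bf Notation.} Vector fields are printed in boldface. We
write $|f|_p$ for the norm in $L^p(\R^3)$, $\hat f(k)=\int\e^{-{\rm i}k\cdot
x}f\d x$, and $B(x,r)$ for an open ball. The mean of a periodic function
over a period cell is $\av f$, and function spaces for periodic functions
refer to that cell. The Leray projector is $\Pi$, its symbol is $\Pi_k$, and
$(\div M)_i=\partial_jM_{ij}$. We set $\sigma(t)=\sqrt{1+t}$. The positive
constants $c,C$ may change at each occurrence, and never depend on $N$ or
$\epsilon$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Cauchy problem for nondecaying data}\label{cauchy}

We begin with small solutions. The kernel $K_t$ of $\e^{t\Delta}\Pi\div$ is
odd, and
\begin{equation}\label{oseen}
 K_t(x)=t^{-2}K_1(x/\sqrt t)\ ,\qquad |K_t(x)|\le C(\sqrt t+|x|)^{-4}\ .
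\end{equation}
Let $\BB(\vv,\ww)(t)=\int_0^tK_{t-s}*(\vv\otimes\ww)(s)\d s$, and let $\cX$
be the space defined by the norm
$$
 \|\vv\|_\cX=\sup_{t\ge0}\sigma(t)|\vv(t)|_\infty+\sup_{x,R}
 \Big(R^{-3}\int_0^{R^2}\!\!\int_{B(x,R)}|\vv|^2\d y\d t\Big)^{1/2}\ .
$$
For $\vv=\e^{t\Delta}\cc$, the second term is by definition
$\|\cc\|_{\BMO}$. This norm is invariant under \eqref{scaling}, and it is
known \cite{KT,LR} that
$$
 \sqrt t\,|\e^{t\Delta}\cc|_\infty\le C\|\cc\|_{\BMO}\ ,\qquad
 \|\Pi\div M\|_{\BMO}\le C|M|_\infty\ .
$$
In particular, for any $s\ge0$,
\begin{equation}\label{kick}
 \|\one_{\{t\ge s\}}\e^{(t-s)\Delta}\cc\|_\cX\le
 C\big(\sigma(s)|\cc|_\infty+\|\cc\|_{\BMO}\big)\ .
\end{equation}

\begin{lemma}\label{KT} Let $\eta_0>0$ be a sufficiently small absolute
constant. If $\|\hh\|_\cX\le\eta_0$, the equation $\UU=\hh-\BB(\UU,\UU)$ has
a unique solution in the ball $\|\UU\|_\cX\le2\eta_0$. The Picard iterates
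stay in this ball and converge to $\UU$, uniformly with respect to $\hh$.
The map $\hh\mapsto\UU$ is $2$-Lipschitz, and $\UU(t)-\hh(t)$ depends only
on the restriction of $\hh$ to $[0,t)$.
\end{lemma}

\begin{proof} Koch and Tataru \cite{KT} proved that $\|\BB(\vv,\ww)\|_\cX\le
C\|\vv\|_\cX\|\ww\|_\cX$, with $\sqrt t$ in place of $\sigma(t)$ in the
norm. The difference matters only for $t\le1$, where it suffices to use
$|K_t|_1\le Ct^{-1/2}$. The contraction principle now applies.
\end{proof}

We fix $\eta_0\le10^{-2}$, small enough for this lemma and for the proofs of
Theorem~\ref{permanence} and Proposition~\ref{absorb}. A divergence free
field $\vv_0$ is called {\it small} if
$\|\e^{t\Delta}\vv_0\|_\cX\le\eta_0/2$. This is the case if $\vv_0=\rot\ba$
and $|\ba|_\infty+|\vv_0|_\infty$ is less than some absolute constant.
Taking $\hh=\e^{t\Delta}\vv_0$, we then obtain a global solution $\vv$ of
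\eqref{NS}, smooth for $t>0$, which we call the {\it small solution}.

An $N$-periodic {\it suitable weak solution} is a distributional solution of
\eqref{NS}, with periodic pressure, such that $\uu\in C_w([0,\infty),L^2)\cap
L^2_{loc}([0,\infty),H^1)$, $\uu(t)\to\uu(0)$ in $L^2$ as $t\to0$, and
\begin{equation}\label{LEI}
 \partial_t|\uu|^2+2|\nabla\uu|^2+\div\big((|\uu|^2+2p)\uu\big)\le
 \Delta|\uu|^2
\end{equation}
in the sense of distributions. Such solutions exist for all divergence free
data in $L^2$, see \cite{CKN,LR}. We call $t$ a {\it continuity time} if
$\uu:[0,\infty)\to L^2$ is strongly continuous at $t$. This is true of
$t=0$ and, by Leray's structure theorem \cite{Le}, of almost every $t>0$.

\begin{lemma}\label{relative} Let $\uu$ be a suitable weak solution, $t_-$ a
continuity time, and $\UU$ a bounded mild solution of \eqref{NS} on
$[t_-,\infty)$, both $N$-periodic. Set
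\begin{gather}\nonumber
 \ww=\uu-\UU\ ,\qquad S=\ww\otimes\ww+\UU\otimes\ww+\ww\otimes\UU\ ,\qquad
 q=(-\Delta)^{-1}\partial_i\partial_jS_{ij}\ ,\\ \label{flux}
 \JJ=|\ww|^2(\ww+\UU)+2q\ww+2(\ww\cdot\UU)\ww-\nabla|\ww|^2\ .
\end{gather}
Then, for $t>t_-$,
\begin{gather}\label{RLEI}
 \partial_t|\ww|^2+\tfrac32|\nabla\ww|^2+\div\JJ\le2|\UU|_\infty^2|\ww|^2\ ,
 \\ \label{global}
 \av{|\ww(t)|^2}\le\av{|\ww(t_-)|^2}\,
 \exp\Big(2\int_{t_-}^t|\UU|_\infty^2\d s\Big)\ .
\end{gather}
\end{lemma}

\begin{proof} Since $\UU$ is smooth for $t>t_-$, we can combine \eqref{LEI}
with the equations for $|\UU|^2$ and $\uu\cdot\UU$. This gives
$\partial_t|\ww|^2+2|\nabla\ww|^2+\div\JJ\le2\UU\cdot((\ww\cdot\nabla)\ww)$,
hence \eqref{RLEI}. Averaging in $x$ yields \eqref{global} for almost all
$t$, and then for all $t$ by weak continuity.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
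\section{First-order asymptotics}\label{first}

In this section we show that a small homogeneous flow follows the heat
equation, as long as the energy of the heat flow decays like $t^{-\gamma}$
with $1<\gamma<5/2$. This is the principle of {\it permanence of large
eddies}.

We assume that $\R^3$ acts measurably on the probability space $\Omega$ by
measure-preserving maps $\tau_x$. A field $X$ is {\it homogeneous} if
$X(x)=X(0)\circ\tau_x$, and we then write $\|X\|_p=(\E|X(0)|^p)^{1/p}$. We
are also given $\sigma$-algebras $\cF(O)$, indexed by the open sets
$O\subset\R^3$, which increase with $O$ and are compatible with
translations. We suppose that $\cF(\emptyset)$ is trivial, and that
$\cF(O)$ and $\cF(O')$ are independent if ${\rm dist}(O,O')\ge1$. They may
be generated by $\WW$, or by any field with range of dependence at most one.

For $r\ge0$, let $d_p(X,r)$ be the distance in $L^p(\Omega)$ from $X(0)$ to
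the $\cF(B(0,r))$-measurable variables. This is a classical way of measuring
dependence, see \cite[\S21]{Bil}. The homogeneous field
$X^r(x)=\E[X(x)\,|\,\cF(B(x,r))]$ satisfies $\|X-X^r\|_p\le2d_p(X,r)$. In
particular $\|X\|_p\le2d_p(X,0)$ if $X$ is centered, and
\begin{equation}\label{product}
 d_p(X\otimes Y,r)\le2\|X\|_{p_1}d_{p_2}(Y,r)+2\|Y\|_{p_1}d_{p_2}(X,r)\ ,
 \quad \frac1p=\frac1{p_1}+\frac1{p_2}\ .
\end{equation}
For $\phi\in L^1\cap L^2$, we set $X(\phi)=\int\phi\,(X-\E X)\d x$. If
$X=X^r$ for some $r\ge1$, then
\begin{equation}\label{averaging}
 \|X(\phi)\|_p\le Cr^{3/2}|\phi|_2\,\|X-\E X\|_p\ ,\qquad 2\le p\le8\ .
\end{equation}
Indeed, divide $\R^3$ into cubes of side $3r$, and the cubes into eight
families with mutual distances at least $3r$. The integrals $\xi_Q$ over the
cubes of one family are independent and centered, so that
$\|\sum\xi_Q\|_p^2\le C\sum\|\xi_Q\|_p^2$ by the Marcinkiewicz-Zygmund
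inequality. It remains to use $\int_Q|\phi|\le(3r)^{3/2}|\phi\one_Q|_2$.

\begin{lemma}\label{kernel} Let $2\le p\le8$, $1\le\beta\le2$, $\sigma\ge1$,
and $\ell>0$. Assume that $|K(x)|\le(\ell+|x|)^{-4}$, and that
$d_p(X,r)\le(\sigma+r)^{-\beta}$ for all $r\ge0$. Then, with an absolute
constant $C$,
$$
 d_p(K*X,r)\le C\rho^{-\beta}\big(\ell^{-1}+(\sigma\rho)^{-1/2}\big)\ ,
 \qquad \rho=\sigma+\ell+r\ .
$$
\end{lemma}

\begin{proof} Suppose first that $|\phi(x)|\le C(\rho+|x|)^{-4}$, so that
$|\phi|_1\le C\rho^{-1}$ and $|\phi|_2\le C\rho^{-5/2}$. Let
$r_i=2^i\sigma$, and let $m$ be the largest index with $r_m\le\rho$. We
write $X=X^{r_0}+\sum_{i=1}^m(X^{r_i}-X^{r_{i-1}})+(X-X^{r_m})$ and apply
\eqref{averaging} to all terms but the last. As
$r_i^{3/2-\beta}\le r_i^{-1/2}\rho^{2-\beta}$, we find
\begin{equation}\label{far}
 \|X(\phi)\|_p\le C\rho^{-5/2}\sum_{i=0}^mr_i^{3/2-\beta}+C\rho^{-1-\beta}
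 \le C\rho^{-\beta}(\sigma\rho)^{-1/2}\ .
\end{equation}
If $\ell\ge\rho/3$, this applies to $K$ itself. If $\sigma\ge\rho/3$, we use
$d_p(K*X,r)\le|K|_1d_p(X,0)\le C\ell^{-1}\rho^{-\beta}$. If $r\ge\rho/3$, we
apply \eqref{far} to $K\one_{\{|x|\ge r/2\}}$. In the remaining integral we
replace $X$ by $X^{r/2}$, which gives an $\cF(B(0,r))$-measurable variable
with an error at most $2|K|_1d_p(X,r/2)\le C\ell^{-1}\rho^{-\beta}$.
\end{proof}

For time-dependent homogeneous fields, we define
$$
 [\vv]_{\beta,p}=\sup_{t,r\ge0}\,(\sigma(t)+r)^\beta\,d_p(\vv(t),r)\ .
$$

\begin{theorem}\label{permanence} Let $1<\beta\le2$. Assume that $\vv_0$ is
homogeneous, centered, almost surely small, and that
$[\e^{t\Delta}\vv_0]_{\beta,8}\le D$. Then the small solution is centered
and satisfies $[\vv]_{\beta,8}\le2D$,
$[\vv-\e^{t\Delta}\vv_0]_{\beta,4}\le CD^2$, and
$$
 \|\vv(t)-\e^{t\Delta}\vv_0\|_4\le C_\beta D^2\sigma(t)^{-(3\beta-1)/2}\ ,
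 \qquad t\ge0\ .
$$
\end{theorem}

\begin{proof} Suppose that $d_p((\ww\otimes\ww)(s),r)\le
\sigma(s)^{-\alpha}(\sigma(s)+r)^{-\beta}$ for all $s,r$. We apply
Lemma~\ref{kernel} with $\ell=\sqrt{t-s}$. Since
$\sigma(s)+\ell\ge\sigma(t)$, we obtain
\begin{equation}\label{bilinear}
 d_p(\BB(\ww,\ww)(t),r)\le\frac{CI_\alpha(t)}{(\sigma(t)+r)^\beta}\ ,\quad
 I_\alpha(t)=\int_0^t\Big(\frac1{\sqrt{t-s}}+
 \frac1{\sqrt{\sigma(s)\sigma(t)}}\Big)\frac{\d s}{\sigma(s)^\alpha}\ .
\end{equation}
A direct calculation gives $I_\beta(t)\le I_1(t)\le\pi+4$ and
$I_\beta(t)\le C_\beta\sigma(t)^{-(\beta-1)/2}$.

The Picard iterates $\vv_m$ are homogeneous, and they are centered because
$K_t$ is odd. As $\|\vv_m(s)\|_\infty\le2\eta_0/\sigma(s)$, \eqref{product}
and \eqref{bilinear} with $\alpha=1$ give
$[\vv_{m+1}]_{\beta,8}\le D+C\eta_0[\vv_m]_{\beta,8}$. If $C\eta_0\le1/2$,
it follows that $[\vv]_{\beta,8}\le2D$, hence
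$\|\vv(s)\|_8\le4D\sigma(s)^{-\beta}$. We now use \eqref{product} with
$p_1=p_2=8$, which gives
\begin{equation}\label{stress}
 d_4((\vv\otimes\vv)(s),r)\le CD^2\sigma(s)^{-\beta}(\sigma(s)+r)^{-\beta}\ .
\end{equation}
The last two assertions follow from \eqref{bilinear} with $\alpha=\beta$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Batchelor-Proudman law}\label{second}

For $\beta=2$, Theorem~\ref{permanence} bounds the nonlinear term by
$Ct^{-5/4}$. We now compute its contribution at this order. For a
homogeneous field $X$, let
$$
 [X]=\sup_{r\ge0}\,(1+r)^{7/4}d_2(X,r)\ .
$$

\begin{lemma}\label{spectral} If $[X]<\infty$, then
$\|X(\phi)\|_2\le C[X]\,|\phi|_2$. The Fourier transform $\Phi_X$ of the
covariance of $X$ is a bounded continuous function, and
$$
 |\Phi_X(k)|\le C[X]^2\ ,\qquad |\Phi_X(k)-\Phi_X(0)|\le C[X]^2|k|^{1/5}\ .
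$$
If $\phi_L=L^{-3/2}\phi(\cdot/L)$, then $X(\phi_L)$ converges in law as
$L\to\infty$ to ${\cal W}(\phi)$, jointly for finitely many $\phi$, where
${\cal W}$ is a Gaussian white noise with covariance $\Phi_X(0)$.
\end{lemma}

\begin{proof} Let $[X]=1$. Applying \eqref{averaging} to the differences
$X^{2^{i+1}r}-X^{2^ir}$ and summing, we find
\begin{equation}\label{tail}
 \|(X-X^r)(\phi)\|_2\le Cr^{-1/4}|\phi|_2\ ,\qquad r\ge1\ .
\end{equation}
With $r=1$ this gives the first bound, hence $|\Phi_X|\le C$. It then shows
that $|\Phi_X-\Phi_{X^r}|\le Cr^{-1/4}$. The covariance of $X^r$ is supported
in $\{|x|\le3r\}$, so that $|\nabla\Phi_{X^r}|\le Cr$ by Bernstein's
inequality. Thus $\Phi_X$ is continuous, and for $|k|\le1$ we choose
$r=|k|^{-4/5}$. Finally, the first bound and \eqref{tail} reduce the last
assertion to the case where $X=X^r$ and $\phi\in C_c(\R^3)$, which is the
central limit theorem for fields with finite range of dependence.
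\end{proof}

The {\it variance per unit volume} of $X$ is $\cV(X)=\tr\Phi_X(0)$. It is
the limit of $\|X(\phi_L)\|_2^2$ when $|\phi|_2=1$, so that $\cV^{1/2}$ is a
seminorm and $\cV(X)\le C[X]^2$.

\begin{theorem}\label{BPlaw} Let $\ba$ be a homogeneous field such that
$\vv_0=\rot\ba$ is almost surely small, and assume that
$$
 d_8(\ba,r)+d_8(\vv_0,r)\le D(1+r)^{-2}\ ,\qquad r\ge0\ .
$$
Let $\vv$ be the small solution, $\Sigma=\int_0^\infty\vv\otimes\vv\d t$,
and $\Sigma^\circ=\Sigma-\frac13(\tr\Sigma)I$. Then $[\Sigma]\le CD^2$, and
$$
 \big|\E|\vv(x,t)|^2-\Lambda t^{-5/2}\big|\le C(D+D^2)^2\,t^{-13/5}\ ,
 \qquad t\ge1\ ,
$$
where $\Lambda$ is the right-hand side of \eqref{res4}. Moreover, the
finite-dimensional distributions of $\xi\mapsto t^{5/4}\vv(\sqrt t\,\xi,t)$
converge as $t\to\infty$ to those of the Gaussian field $K_1*{\cal W}$. Here
${\cal W}$ is a matrix-valued white noise with covariance
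$\Phi_{A-\Sigma}(0)$, and $A_{ij}=\epsilon_{ijl}a_l$.
\end{theorem}

\begin{proof} We have $\vv_0=\div A$, hence $\e^{t\Delta}\vv_0=K_t*A$. For
$t\ge1$ we apply Lemma~\ref{kernel} to this expression. For $t\le1$ we apply
it to $\vv_0$ and to the heat kernel, which is bounded by
$C\sqrt t\,(\sqrt t+|x|)^{-4}$. This gives $[\e^{t\Delta}\vv_0]_{2,8}\le CD$,
so that Theorem~\ref{permanence} applies with $\beta=2$. By \eqref{stress},
the field $Y(s)=(\vv\otimes\vv)(s)$ satisfies
$$
 \|Y(s)\|_2\le CD^2(1+s)^{-2}\ ,\qquad [Y(s)]\le CD^2(1+s)^{-9/8}\ .
$$
In particular $[\Sigma]\le CD^2$. The difference $\vv(t)-K_t*(A-\Sigma)$ is
equal to
$$
 \int_0^{t/2}(K_t-K_{t-s})*Y(s)\d s+\int_{t/2}^\infty K_t*Y(s)\d s
 -\int_{t/2}^tK_{t-s}*Y(s)\d s\ .
$$
All kernels have zero integral. For the first two terms we use
Lemma~\ref{spectral}, with $|K_t-K_{t-s}|_2\le Cst^{-9/4}$ and
$|K_t|_2\le Ct^{-5/4}$. For the third we use $|K_{t-s}|_1\le
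C(t-s)^{-1/2}$. We find
\begin{equation}\label{profile}
 \|\vv(t)-K_t*(A-\Sigma)\|_2\le CD^2t^{-11/8}\ ,\qquad t\ge1\ .
\end{equation}
The Gaussian limit follows from \eqref{profile}, \eqref{oseen}, and
Lemma~\ref{spectral}.

The symbol of $K_t$ is $Z\mapsto{\rm i}\,\e^{-t|k|^2}\Pi_kZk$. We express
$\|K_t*(A-\Sigma)\|_2^2$ as an integral over $k$, and we replace
$\Phi_{A-\Sigma}(k)$ by its value at $k=0$. The error is at most
$C(D+D^2)^2t^{-13/5}$, and the main term is
$$
 \frac1{(2\pi)^3}\int_{\R^3}\e^{-2t|k|^2}\,\E|\Pi_kZk|^2\d k\ ,
$$
where $Z$ is a centered random matrix with covariance $\Phi_{A-\Sigma}(0)$.
Let $Z^a$ and $Z^\circ$ be its antisymmetric and traceless symmetric parts.
Multiples of the identity do not contribute, and the mean of
$|\Pi_nZn|^2=|Zn|^2-(n\cdot Zn)^2$ over the unit sphere is
$\frac13|Z^a|^2+\frac15|Z^\circ|^2$. Since $\E|Z^a|^2=2\cV(\ba)$,
$\E|Z^\circ|^2=\cV(\Sigma^\circ)$, and
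$$
 \frac1{(2\pi)^3}\int_{\R^3}|k|^2\e^{-2t|k|^2}\d k=
 \frac34\,(8\pi)^{-3/2}t^{-5/2}\ ,
$$
the main term is $\Lambda t^{-5/2}$. In view of \eqref{profile}, the proof
is complete.
\end{proof}

\begin{remark} For the heat flow, only the first term of \eqref{res4} is
present. In the isotropic case it is a multiple of the initial value of
Loitsyansky's integral. Thus the nonlinearity can only increase the
prefactor. We shall see in \eqref{variance} that it does increase it.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Relaxation of sparse perturbations}\label{sparse}

This section is deterministic. All functions are $N$-periodic, and all
constants are absolute. We denote by $P_R$ both the Poisson kernel
$\pi^{-2}R(R^2+|x|^2)^{-2}$ and the convolution with it. It has the same
decay as the kernel of the pressure gradient, and
\begin{equation}\label{poisson}
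 P_RP_{R'}=P_{R+R'}\ ,\quad |\nabla P_R|\le\frac2RP_R\ ,\quad
 \Big(\frac R{R'}\Big)^3P_R\le P_{R'}\le\frac{R'}RP_R\quad(R\le R')\ .
\end{equation}
Let $F(s)=0$ for $s\le1$, $F(s)=\frac12(s-1)^2$ for $1\le s\le2$, and
$F(s)=s-\frac32$ for $s\ge2$. The operator
$$
 T_Rf=R^{-5/2}F\big(R^{5/2}P_Rf\big)
$$
averages a density at scale $R$, and discards what lies below the level
$R^{-5/2}$. This level is smaller than the critical energy density $R^{-2}$,
but larger than the density $R^{-3}$ left by an eddy of fixed energy.

\begin{theorem}\label{relax} There exist $\bar R,C>0$ with the following
property. Let $\vv$ be a small solution, and let $\uu$ be a suitable weak
solution such that $\ww_0=\uu(0)-\vv(0)=\Pi\div M_0$, with $M_0\in L^1$. Let
$R_1\ge\bar R$ and $R_{j+1}=R_j^{30}$. Then, for $n\ge1$ and $t=R_n^2$,
\begin{equation}\label{relaxbd}
 \av{|\uu(t)-\vv(t)|^2}\le\frac{C}{R_1^{1/80}\,t}+Ct^{3/2}
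 \big\langle T_{R_n}\cdots T_{R_1}\big(|\ww_0|^2+|M_0|\big)\big\rangle\ .
\end{equation}
\end{theorem}

No smallness of $\ww_0$ is assumed. The proof uses the functionals
$$
 \cH_j(f)=\av{T_{R_n}\cdots T_{R_j}f}\quad(1\le j\le n)\ ,\qquad
 \cH_{n+1}(f)=\av f\ ,
$$
and two propositions. In both of them $\uu,\UU,\ww$ are as in
Lemma~\ref{relative}, and $t_-<t_+$ are continuity times. The first one says
that sparseness at all scales $R_j,\dots,R_n$ persists during a time $R_j^2$.

\begin{proposition}\label{monotone} There exists $C_*>0$ such that the
following holds if $R=R_j\ge10^{12}$. Assume that
$\dot\theta=-(3|\UU|_\infty^2+C_*R^{-2})\theta$ and $\theta\ge R^{-1/4}$ on
$[t_-,t_+]$. Given $f_*\in L^1$ with $f_*\ge0$, let
$$
 f(t)=\theta(t)|\ww(t)|^2+\int_{t_-}^t\theta\,
 \big(|\nabla\ww|^2+R^{-2}|\ww|^2\big)\d s+f_*\ .
$$
Then $\cH_j(f(t_+))\le\cH_j(f(t_-))$.
\end{proposition}

The second one, stated at unit scale, allows us to transfer to $\UU$ the
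part of $\ww$ which lies below the threshold.

\begin{proposition}\label{absorb} There exist $\delta_0,C>0$ such that the
following holds if $0<\delta\le\delta_0$, $t_-\le\frac14$, and
$\frac12\le t_+\le1$. Assume that $|\UU(t)|_\infty\le2\eta_0t^{-1/2}$, that
$\int_{t_-}^{t_+}|\UU|_\infty^2\d t\le\delta^{-1/2}$, and that
$\ww(t_-)=\Pi\div M_-$ with $M_-\in L^1$. Let
$$
 \cE=P_1\Big(|\ww(t_+)|^2+\int_{t_-}^{t_+}\big(|\nabla\ww|^2+|\ww|^2\big)\d t
 +|M_-|\Big)\ .
$$
Then $\ww(t_+)=\cc+\ww_+$, where $\ww_+=\Pi\div M_+$ and
$$
 |\cc|_\infty+\|\cc\|_{\BMO}\le C\delta^{1/40}\ ,\qquad
 P_1\big(|\ww_+|^2+|M_+|\big)\le\frac C\delta\,
 P_1\big(\cE\one_{\{\cE\ge\delta\}}\big)\ .
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{relax}] Let $t_0=0$, $R_0=1$, and choose
continuity times $t_j\in[R_j^2/2,R_j^2]$. We shall construct divergence free
fields $\cc_1,\dots,\cc_n$ such that
\begin{equation}\label{cbound}
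 R_j|\cc_j|_\infty+\|\cc_j\|_{\BMO}\le CR_j^{-1/160}\ .
\end{equation}
Given $\cc_1,\dots,\cc_j$, let $\UU_j$ be obtained from Lemma~\ref{KT} with
$$
 \hh(t)=\e^{t\Delta}\vv(0)+\sum_{i=1}^j\one_{\{t\ge t_i\}}
 \e^{(t-t_i)\Delta}\cc_i\ .
$$
By \eqref{kick}, this is legitimate if $\bar R$ is large, and
\begin{equation}\label{Ubound}
 \|\UU_j\|_\cX\le2\eta_0\ ,\qquad \|\UU_j-\vv\|_\cX\le CR_1^{-1/160}\ .
\end{equation}
Moreover $\UU_0=\vv$, $\UU_j$ is a mild solution on $[t_j,\infty)$, and
$\UU_j(t_j)=\UU_{j-1}(t_j)+\cc_j$. We shall also arrange that
$\ww_j:=\uu(t_j)-\UU_j(t_j)=\Pi\div M_j$, and that the densities
$g_j=|\ww_j|^2+|M_j|$ satisfy
\begin{equation}\label{step}
 \cH_{j+1}(R_j^{-3}g_j)\le\cH_j(R_{j-1}^{-3}g_{j-1})\ ,\qquad 1\le j\le n\ .
\end{equation}

Assume that this is done up to the index $j-1$. Let $R=R_j$,
$\UU=\UU_{j-1}$, and $[t_-,t_+]=[t_{j-1},t_j]$. In
Proposition~\ref{monotone} we take $\theta(t_-)=R_{j-1}^{-3}\ge R^{-1/10}$
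and $f_*=R_{j-1}^{-3}|M_{j-1}|$. Since
$\int_0^{R^2}|\UU|_\infty^2\d t\le4\eta_0^2\log(1+R^2)$, we have
$$
 \theta\ge\e^{-C_*}R^{-1/10}(1+R^2)^{-12\eta_0^2}\ge R^{-1/4}
$$
if $\bar R$ is large. Therefore
\begin{equation}\label{step1}
 \cH_{j+1}(T_Rf(t_j))=\cH_j(f(t_j))\le\cH_j(R_{j-1}^{-3}g_{j-1})\ .
\end{equation}

Next we rescale by \eqref{scaling}, which replaces $M_{j-1}(x)$ by
$M_{j-1}(Rx)$, and we apply Proposition~\ref{absorb} with
$\delta=3R^{-1/4}$. Its assumptions hold if $\bar R$ is large. Scaling back,
we obtain $\cc_j$ satisfying \eqref{cbound}, together with $\ww_j$ and
$M_j$. In the original variables,
$$
 \cE=P_R\Big(R^2|\ww(t_j)|^2+\int_{t_{j-1}}^{t_j}
 \big(R^2|\nabla\ww|^2+|\ww|^2\big)\d t+|M_{j-1}|\Big)\le R^{9/4}P_Rf(t_j)\ .
$$
On the set $\{\cE\ge\delta\}$ we thus have $R^{5/2}P_Rf(t_j)\ge3$. As
$F(s)\ge s/2$ for $s\ge3$, it follows that
$\cE\one_{\{\cE\ge\delta\}}\le2R^{9/4}T_Rf(t_j)$. Hence
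$$
 P_Rg_j\le CR^{5/2}P_RT_Rf(t_j)\le R^3P_RT_Rf(t_j)\ .
$$
By the semigroup property, $\cH_{j+1}(g)$ is a nondecreasing function of
$P_Rg$. Thus \eqref{step} follows from \eqref{step1}, and the construction
is complete.

Iterating \eqref{step}, we get $\av{g_n}\le R_n^3\cH_1(g_0)$. By
\eqref{global}, $\av{|\uu(t)-\UU_n(t)|^2}\le2\av{g_n}$ for $t=R_n^2$.
Together with \eqref{Ubound}, this proves \eqref{relaxbd}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gaussian initial data}\label{gauss}

We can now prove our main result. In this section, constants may depend on
$\gamma$ and $\varphi$.

\begin{theorem}\label{main} Let $1<\gamma\le5/2$, and let $\varphi$ be a
real Schwartz function. There exist $\epsilon_0,c,C,\nu>0$ such that the
following holds for $0<\epsilon\le\epsilon_0$. For each $N\ge1$, let $\uu^N$
be any random $N$-periodic suitable weak solution with initial data
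\eqref{data}, and let $E_N(t)=\E\av{|\uu^N(t)|^2}$. Then \eqref{res1} and
\eqref{res2} hold. The constant $\Lambda$ does not depend on the choice of
the solutions. It satisfies \eqref{res3} if $\gamma=5/2$, and
\begin{equation}\label{linconst}
 \Lambda=\frac{\Gamma(\gamma)}{2^{\gamma+1}\pi^2}\,\epsilon^2
 \hat\varphi(0)^2\qquad\hbox{if }\gamma<5/2\ .
\end{equation}
\end{theorem}

\begin{proof} {\bf a) Truncation of the data.} In this step
$1\le N\le\infty$. Let $1=\sum_{l\ge0}\chi_l(k)$ be a smooth radial dyadic
partition of unity on $\R^3\setminus\{0\}$, with $\chi_0$ supported in
$\{|k|\ge1/2\}$ and $\chi_l$ in $\{2^{-l-1}\le|k|\le2^{-l+1}\}$ for $l\ge1$.
Let $G=\e^{-|x|}/(8\pi)$ be the kernel of $(1-\Delta)^{-2}$. Then
$$
 \uu_0^N=\rot G*\sum_{l\ge0}\bb_l\ ,\qquad
 \bb_l=\epsilon\,\varphi_l*\WW^N\ ,\qquad
 \hat\varphi_l=\chi_l\,(1+|k|^2)^2|k|^{\gamma-5/2}\hat\varphi\ .
$$
Set $\alpha=(\gamma-1)/2\in(0,3/4]$. We have $|\hat\varphi_l|_\infty\le
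C2^{3l/2}$ and, by Parseval's identity, $\|\bb_l\|_2\le C\epsilon
4^{-\alpha l}$ uniformly in $N$.

Let $\tilde\bb_l(x)$ be the nearest point to $\bb_l(x)$ in the closed ball of
radius $\lambda_l=\lambda2^{-\alpha l}$ centered at the origin. We fix
$\lambda>0$, depending only on $\gamma$, so that
$$
 \vv_0^N=\rot G*\sum_{l\ge0}\tilde\bb_l
$$
is always small, and we denote by $\vv^N$ the small solution. Then
$\ww_0=\uu_0^N-\vv_0^N=\rot G*\zz$, where $\zz=\sum\zz_l$ and
$\zz_l=\bb_l-\tilde\bb_l$. Thus $\ww_0=\Pi\div M_0$, where $M_0$ is the
antisymmetric matrix associated with $G*\zz$. The functions
$h_l=\lambda_l^{-1/2}(|\bb_l|-\lambda_l/2)_+$ satisfy $|\zz_l|\le h_l^2$ and
$|\zz_l|^2\le\lambda_lh_l^2$. Since $\bb_l(x)$ is Gaussian, we have for
small $\epsilon$
\begin{equation}\label{hbound}
 \|h_l\|_{16}\le\exp(-c\,4^{\alpha l}/\epsilon^2)\ .
\end{equation}
By the Cauchy-Schwarz inequality, $|\zz|^2+|\zz|\le C\sum h_l^2$. Moreover
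$|\nabla G|=G$ and $P_RG\le CP_R$ for $R\ge1$. Hence, for a suitable
constant $C'$,
\begin{equation}\label{f0}
 P_R\big(|\ww_0|^2+|M_0|\big)\le P_Rf_0\quad(R\ge1)\ ,\qquad
 \hbox{where }f_0=C'\sum_{l\ge0}h_l^2\ .
\end{equation}

\smallskip\noindent{\bf b) Comparison with the small solution.} We claim
that, for $N<\infty$,
\begin{equation}\label{compare}
 \E\av{|\uu^N(t)-\vv^N(t)|^2}\le\frac{\e^{-c/\epsilon^2}}{1+t}\ ,\qquad
 0\le t\le N^2\ .
\end{equation}
By \eqref{hbound}, $m_0:=\E f_0\le R_*^{-100}$, where
$R_*=\e^{c'/\epsilon^2}$ for some $c'>0$. If $t\le R_*^2$, the left-hand side
of \eqref{compare} is at most $(1+t)m_0$ by \eqref{global}, which suffices.
If $R_*^2<t\le N^2$, we choose $n\ge1$ and $R_1\in[R_*,R_*^{30})$ so that
$R_n=\sqrt t$. Let $f_j=T_{R_j}f_{j-1}$ and $m_j=\E f_j$, which does not
depend on $x$. We shall prove by induction that
\begin{equation}\label{mj}
 m_j\le\tfrac14R_{j+1}^{-5/2}\ ,\qquad 0\le j\le n\ .
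\end{equation}
For $j=n$ this gives $m_n\le t^{-75/2}$, and \eqref{compare} then follows
from \eqref{f0} and Theorem~\ref{relax}.

The case $j=0$ is clear. Assume that \eqref{mj} holds for $j-1$, and let
$R=R_j\le N$. Let $f_0'$ be the part of the sum \eqref{f0} where $2^l\le
R^{1/20}$, and let $f_i'=T_{R_i}f_{i-1}'$. Since $0\le F'\le1$, we have
$f_i'\le f_i$ and
\begin{equation}\label{lowfreq}
 \E(f_j-f_j')\le\E(f_0-f_0')\le C\exp(-cR^{\alpha/10})\ .
\end{equation}
We now estimate the effect on $Z=(P_Rf_{j-1}')(0)^{1/2}$ of adding to
$\WW^N$ a periodic function in $L^2$. The map $\WW^N\mapsto h_l$ is Lipschitz
for the $L^2$ norm of the period cell, with constant
$\epsilon\lambda_l^{-1/2}|\hat\varphi_l|_\infty\le C4^l$. Hence
$\WW^N\mapsto(f_0')^{1/2}$ is Lipschitz with constant $CR^{1/10}$. The
function $s\mapsto F(s^2)^{1/2}$ is $2$-Lipschitz, and for every $\rho>0$
$$
 \big|(P_\rho f)^{1/2}-(P_\rho g)^{1/2}\big|^2\le
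 P_\rho\big(|f^{1/2}-g^{1/2}|^2\big)\ .
$$
Therefore each map $f^{1/2}\mapsto(T_{R_i}f)^{1/2}$ is $2$-Lipschitz in
$L^2$. Finally, the periodization of $P_R$ is bounded by $CR^{-3}$, because
$R\le N$. As $2^j\le R^{1/20}$, the Lipschitz constant $L$ of $Z$ satisfies
$$
 L\le C\,2^jR^{1/10}R^{-3/2}\le CR^{-27/20}\ .
$$
By the Gaussian concentration inequality \cite{Led}, the probability that
$Z\ge\E Z+s$ is at most $\exp(-s^2/(2L^2))$. Now $\E Z\le m_{j-1}^{1/2}\le
\frac12R^{-5/4}$ and $f_j'(0)\le Z^2\one_{\{Z\ge R^{-5/4}\}}$, so that
$\E f_j'\le C\exp(-cR^{1/5})$. Together with \eqref{lowfreq}, this gives
$m_j\le\frac14R^{-75}$ if $R_*$ is large, which is \eqref{mj}.

Since $|\vv^N|\le2\eta_0/\sigma(t)$, \eqref{compare} proves \eqref{res1} for
$t\le N^2$. As $\uu^N$ has zero mean, the energy and Poincar\'e inequalities
give $E_N(t)\le E_N(s)\exp(-8\pi^2(t-s)/N^2)$ for almost all $s<t$. This
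extends \eqref{res1} to $t>N^2$.

\smallskip\noindent{\bf c) The infinite volume limit.} We omit the
superscript when $N=\infty$. Since $\varphi_l$ is a Schwartz function,
$\bb_l(x)$ converges in $L^2(\Omega)$ as $N\to\infty$, for all $l$ and $x$.
By dominated convergence, so do $\vv_0^N(x)$ and all Picard iterates. Hence
$\vv^N(x,t)\to\vv(x,t)$ in $L^2(\Omega)$. The law of $\vv^N$ is translation
invariant, and we deduce from \eqref{compare} that
\begin{equation}\label{limit}
 \limsup_{N\to\infty}\big|E_N(t)-\|\vv(t)\|_2^2\big|\le
 \frac{\e^{-c/\epsilon^2}}{1+t}\ .
\end{equation}

\smallskip\noindent{\bf d) Asymptotics of the small solution.} We use the
$\sigma$-algebras generated by $\WW$. Summing over the dyadic pieces, we see
that $\e^{t\Delta}\uu_0=\epsilon H_t*\WW$ with
$|H_t(x)|\le C(\sigma(t)+|x|)^{-\gamma-3/2}$. Therefore
\begin{equation}\label{lin1}
 d_8(\e^{t\Delta}\uu_0,r)\le C\epsilon\,(\sigma(t)+r)^{-\gamma}\ .
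\end{equation}
Next, $d_8(\zz_l,r)$ is bounded both by $\|h_l\|_{16}^2$ and by
$2d_8(\bb_l,r)\le C(1+2^{-l}r)^{-4}$. Taking the geometric mean and summing,
we find $d_8(\zz,r)\le\e^{-c/\epsilon^2}(1+r)^{-2}$. Since
$|\nabla\e^{t\Delta}G|\le C(\sigma(t)+|x|)^{-4}$, Lemma~\ref{kernel} gives
\begin{equation}\label{lin2}
 d_8(\e^{t\Delta}\ww_0,r)\le\e^{-c/\epsilon^2}\sigma(t)^{-1/2}
 (\sigma(t)+r)^{-2}\ .
\end{equation}
Thus Theorem~\ref{permanence} applies with $\beta=\min(\gamma,2)$ and
$D=C\epsilon$. Using \eqref{lin2} again, we get
\begin{equation}\label{lin3}
 [\vv-\e^{t\Delta}\uu_0]_{\beta,4}\le C\epsilon^2\ ,\qquad
 \|\vv(t)-\e^{t\Delta}\uu_0\|_2\le C\epsilon^2\sigma(t)^{-(3\beta-1)/2}\ .
\end{equation}

If $\gamma<5/2$, then $(3\beta-1)/2>\gamma$. With $\Lambda$ given by
\eqref{linconst}, we have
$$
 \|\e^{t\Delta}\uu_0\|_2^2=\frac{2\epsilon^2}{(2\pi)^3}\int_{\R^3}
 |k|^{2\gamma-3}|\hat\varphi|^2\e^{-2t|k|^2}\d k
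 =\Lambda t^{-\gamma}+O(\epsilon^2t^{-\gamma-1})\ ,
$$
and \eqref{res2} follows from \eqref{limit} and \eqref{lin3}.

If $\gamma=5/2$, then $\vv_0=\rot\ba$ with $\ba=\epsilon\varphi*\WW-G*\zz$.
By Lemma~\ref{kernel}, $d_8(G*\zz,r)\le\e^{-c/\epsilon^2}(1+r)^{-2}$. Hence
Theorem~\ref{BPlaw} applies with $D=C\epsilon$ and yields \eqref{res2}.
Moreover $\cV(\ba)=3\epsilon^2\hat\varphi(0)^2+O(\e^{-c/\epsilon^2})$. To
evaluate $\cV(\Sigma^\circ)$, let
$\Sigma_2=\int_0^\infty\e^{t\Delta}\uu_0\otimes\e^{t\Delta}\uu_0\d t$. From
\eqref{product}, \eqref{lin1}, and \eqref{lin3} we obtain, as in the proof
of Theorem~\ref{BPlaw}, $[\Sigma_2]\le C\epsilon^2$ and
$[\Sigma-\Sigma_2]\le C\epsilon^3$. The spectral density of $\uu_0$ is
$\epsilon^2|k|^2|\hat\varphi|^2\Pi_k$. For a symmetric matrix $H$, Wick's
formula therefore gives
$$
 \cV(\tr H\Sigma_2)=\frac{2\epsilon^4}{(2\pi)^3}\int_{\R^3}
 \Big(\int_0^\infty\e^{-2t|k|^2}\d t\Big)^2|k|^4|\hat\varphi|^4
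 \tr(H\Pi_kH\Pi_k)\d k\ .
$$
The sum of $\tr(H\Pi_kH\Pi_k)$ over an orthonormal basis of traceless
symmetric matrices is $3-\frac23=\frac73$. We conclude that
\begin{equation}\label{variance}
 \cV(\Sigma^\circ)=\tfrac76\,\epsilon^4|\varphi*\varphi|_2^2
 +O(\epsilon^5)\ .
\end{equation}
Inserting these values into \eqref{res4}, we obtain \eqref{res3}.
\end{proof}

The theorem carries over to homogeneous flows on $\R^3$ obtained by letting
the period tend to infinity. Let $y_N$ be uniformly distributed in the
period cell and independent of $\WW$ and $\uu^N$.

\begin{corollary}\label{whole} Under the assumptions of Theorem~\ref{main},
let $\uu$ be any limit in law of $\uu^N(x+y_N,t)$ in
$L^2_{loc}(\R^3\times[0,\infty))$, along a sequence $N\to\infty$. Then
$E(t)=\E\int_{[0,1]^3}|\uu(x,t)|^2\d x$ satisfies $E(t)\le C/(1+t)$ for
almost all $t\ge0$, and
$$
 |E(t)-\Lambda t^{-\gamma}|\le C\epsilon^2t^{-\gamma-\nu}+
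 \e^{-c/\epsilon^2}t^{-1}\qquad\hbox{for almost all }t\ge1\ .
$$
\end{corollary}

\begin{proof} We translate $\vv^N$ by the same vector $y_N$, which does not
change its law. Along a subsequence, the translated pairs converge in law to
a pair $(\uu,\vv')$, where $\vv'$ has the law of $\vv$. We integrate
\eqref{compare} over an arbitrary time interval and apply Fatou's lemma.
This shows that $\E\int_{[0,1]^3}|\uu-\vv'|^2\d x\le\e^{-c/\epsilon^2}/(1+t)$
for almost all $t$, and we conclude by step d) above.
\end{proof}

\begin{remark}\label{remainder} We do not know whether the last term in
\eqref{res2} can be removed. The following heuristic argument suggests that
this is tied to the uniqueness problem. If a strong eddy had two
continuations with different values of $\iint\uu\otimes\uu\d x\d t$, one
could correlate the choices made by all such eddies over a distance $L$.
This would produce a velocity of order $\e^{-c/\epsilon^2}/L$ at time $L^2$,
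which is the size allowed by \eqref{res2}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{A monotone functional for the local energy}\label{appA}

We prove Proposition~\ref{monotone}, working first at unit scale. Given a
periodic field $\ww\in L^2$, let
\begin{equation}\label{rdef}
 r(x)=\min\Big\{s\ge1\,\Big|\,\int_{\R^3}\frac{|\ww(y)|^2}{(s+|x-y|)^4}\d y
 \le1\Big\}\ .
\end{equation}
The function $r$ is finite and $1$-Lipschitz, and the integral is equal to
$1$ for $s=r(x)$ if $r(x)>1$. We are interested in periodic weights
$\psi\ge0$ of class $C^1$ such that
\begin{equation}\label{adm}
 P_1\psi\le2\psi\ ,\qquad |\nabla\psi|\le C_0\,r^{-2}\psi\ .
\end{equation}

\begin{lemma}\label{weight} Let $\rho_1=1$, $\rho_{i+1}\ge256\rho_i$, and
$0<\kappa_i\le10^{-3}\rho_i^{-2}$. Given $f_0\in L^1$ with $f_0\ge|\ww|^2$,
define for $1\le i\le n$
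$$
 f_i=\kappa_iF(P_{\rho_i}f_{i-1}/\kappa_i)\ ,\quad
 \chi_i=F'(P_{\rho_i}f_{i-1}/\kappa_i)\ ,\quad
 \psi_i=P_{\rho_i}(\chi_i\psi_{i+1})\ ,
$$
where $\psi_{n+1}=1$. Then $\psi=\psi_1$ satisfies \eqref{adm} with an
absolute constant $C_0$.
\end{lemma}

\begin{proof} By \eqref{poisson}, $P_1\psi_1\le2\psi_1$ and
$|\nabla\psi_1|\le2\psi_1$. It is thus sufficient to bound $\nabla\psi_1(x)$
when $r=r(x)$ exceeds a large absolute constant. We take $x=0$. Let $m\le n$
be the largest index such that $\rho_m\le r^2$. For $i\le m$, let
$s_i=r\rho_i^{5/8}\ge\rho_i$.

We first show that
\begin{equation}\label{saturate}
 \chi_i=1\quad\hbox{on }B(0,s_i)\ ,\qquad 1\le i\le m\ .
\end{equation}
Set $\mu_i=s_i^3P_{s_i}f_{i-1}(0)$. Then $\mu_1\ge\pi^{-2}r^4$ by
\eqref{rdef}. The kernel $s^3P_s$ increases with $s$, and $f_i\ge
P_{\rho_i}f_{i-1}-2\kappa_i$. Hence, for $i<m$,
$$
 \mu_{i+1}\ge s_i^3\big(P_{s_i+\rho_i}f_{i-1}(0)-2\kappa_i\big)
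 \ge\tfrac18\mu_i-2\cdot10^{-3}r^3\ .
$$
If $\mu_i\ge\pi^{-2}r^4\rho_i^{-1/2}$, then $\mu_i\ge\pi^{-2}r^3$ and
therefore $\mu_{i+1}\ge\mu_i/16$. By induction,
$\mu_i\ge\pi^{-2}r^4\rho_i^{-1/2}$ for all $i\le m$. If $|z|\le s_i$, we have
$\rho_i^2+|z-y|^2\le3(s_i^2+|y|^2)$, so that
$$
 P_{\rho_i}f_{i-1}(z)\ge\frac{\rho_i\mu_i}{9s_i^4}\ge
 \frac1{9\pi^2\rho_i^2}\ge2\kappa_i\ .
$$
This proves \eqref{saturate}.

Let $\Psi=\psi_{m+1}$. Whether $m<n$ or $m=n$, we can write
$\Psi=P_{r^2}h$ with $h\ge0$. By \eqref{poisson}, for all $s\ge0$,
\begin{equation}\label{Psi}
 P_s\Psi\le(1+sr^{-2})\Psi\ ,\qquad |\nabla P_s\Psi|\le2r^{-2}P_s\Psi\ ,
\end{equation}
where $P_0$ is the identity. Set $L_i=\rho_1+\dots+\rho_i\le2\rho_i$. As
$0\le\chi_i\le1$ and $L_m\le2r^2$, we have $\psi_{i+1}\le3\Psi$ for $i\le m$.
Moreover,
\begin{equation}\label{expand}
 \psi_1=P_{L_m}\Psi-\sum_{i=1}^mP_{L_i}\big((1-\chi_i)\psi_{i+1}\big)\ .
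\end{equation}
If $|y|\ge s_i$, then $|\nabla P_{L_i}(y)|\le C\rho_is_i^{-2}P_{s_i}(y)$.
Since $\rho_is_i^{-2}=r^{-2}\rho_i^{-1/4}$ and $s_ir^{-2}\le\rho_i^{1/8}$, it
follows from \eqref{saturate}--\eqref{expand} that
$$
 |\nabla\psi_1(0)|\le Cr^{-2}\Psi(0)\Big(1+\sum_{i=1}^m\rho_i^{-1/8}\Big)
 \le Cr^{-2}\Psi(0)\ .
$$

It remains to show that $\psi_1(0)\ge c\Psi(0)$. If we replace $\Psi$ by
$\tilde\Psi=\min(\Psi,\Psi(0))$ in the recursion which defines
$\psi_m,\dots,\psi_1$, these functions decrease and become bounded by
$\Psi(0)$. The analogue of \eqref{expand} then gives
$$
 \psi_1(0)\ge P_{L_m}\tilde\Psi(0)-C\Psi(0)\sum_{i=1}^m\frac{\rho_i}{s_i}
 \ge P_{L_m}\tilde\Psi(0)-Cr^{-1/4}\Psi(0)\ .
$$
By \eqref{Psi}, $\tilde\Psi\ge\e^{-2}\Psi(0)$ on $B(0,r^2)$, hence
$P_{L_m}\tilde\Psi(0)\ge c\Psi(0)$. As $r$ is large, the claim follows.
\end{proof}

\begin{lemma}\label{fluxlemma} Let $\ww\in H^1$ be divergence free, let
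$\UU\in L^\infty$, and define $\JJ$ by \eqref{flux}. If $\psi$ satisfies
\eqref{adm}, then
$$
 |\av{\JJ\cdot\nabla\psi}|\le\tfrac12\av{\psi|\nabla\ww|^2}+
 \big(|\UU|_\infty^2+C_1\big)\av{\psi|\ww|^2}\ ,
$$
where $C_1$ depends only on $C_0$.
\end{lemma}

\begin{proof} Let $B_x=B(x,\max(2,r(x)/2))$. In $B_x$ the function $r$ is
comparable to $r(x)$, and therefore $\psi$ is comparable to $\psi(x)$. By
\eqref{rdef} and \eqref{adm},
\begin{equation}\label{harnack}
 \sup_{B_x}|\nabla\psi|\le Cr(x)^{-2}\psi(x)\ ,\qquad
 \int_{B_x}|\ww|^2\d y\le Cr(x)^4\ .
\end{equation}
Using smooth dyadic cutoffs, we write $1/(4\pi|x|)=\sum\cN_\rho$, where
$\rho=1,2,4,\dots$. Here $\cN_1$ is supported in $\{|x|\le1/8\}$, and
$\cN_\rho$ in $\{\rho/32\le|x|\le\rho/8\}$ for $\rho\ge2$. Let
$q_\rho=\partial_i\partial_j\cN_\rho*S_{ij}$. Then
$\nabla q=\sum\nabla q_\rho$. As $\div\ww=0$, only $\nabla q$ enters the
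quantity $\av{q\ww\cdot\nabla\psi}$.

Let $\JJ_1$ be defined as $\JJ$, with $q_1$ in place of $q$. Denote by $a$
and $b$ the integrals of $|\ww|^2$ and $|\nabla\ww|^2$ over $B(x,2)$. The
Calder\'on-Zygmund inequality in $L^{3/2}$ and $L^2$ and the
Gagliardo-Nirenberg inequality give
$$
 \int_{B(x,1)}|\JJ_1|\d y\le C\big(a^{3/4}(a+b)^{3/4}+|\UU|_\infty a
 +(ab)^{1/2}\big)\ .
$$
By \eqref{harnack}, $a^{1/2}\le Cr(x)^2$. Thus, for any $\varepsilon>0$,
$$
 \int_{B(x,1)}|\JJ_1||\nabla\psi|\d y\le\psi(x)\big(\varepsilon b+
 C_\varepsilon(1+|\UU|_\infty)a\big)\ .
$$
Averaging over $x$ and choosing $\varepsilon$ small, we find
\begin{equation}\label{local}
 |\av{\JJ_1\cdot\nabla\psi}|\le\tfrac12\av{\psi|\nabla\ww|^2}+
 C(1+|\UU|_\infty)\av{\psi|\ww|^2}\ .
\end{equation}

For $\rho\ge2$ we have $|\av{q_\rho\ww\cdot\nabla\psi}|\le\av{|S||Z_\rho|}$,
where $Z_\rho=\nabla^2\cN_\rho*(\ww\cdot\nabla\psi)$. We use two bounds on
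$Z_\rho(y)$. If $\rho\le4r(y)$, then $B(y,\rho/8)\subset B_y$, and
\eqref{harnack} gives
\begin{equation}\label{Z1}
 |Z_\rho(y)|\le C\rho^{-3/2}\psi(y)\ .
\end{equation}
On the other hand, $\ww\cdot\nabla\psi=\div(\psi\ww)$, so that for every
$\rho\ge2$
\begin{equation}\label{Z2}
 |Z_\rho(y)|\le C\int_{\rho/32\le|x-y|\le\rho/8}
 \frac{\psi(x)|\ww(x)|}{|x-y|^4}\d x\ .
\end{equation}
Now $|S|\le|\ww|^2+2|\UU|_\infty|\ww|$. For the second term we use
\eqref{Z2} for all $\rho$, which gives a total contribution at most
$C|\UU|_\infty\av{\psi|\ww|\,P_1|\ww|}$. For the first term we use
\eqref{Z1} if $\rho\le4r(y)$, which contributes $C\av{\psi|\ww|^2}$. If
$\rho>4r(y)$ we use \eqref{Z2}. In that integral $r(y)\le8|x-y|$, hence
$r(x)\le9|x-y|$. The contribution is thus at most $C\av{\psi|\ww|\,m}$, where
$$
 m(x)=\int_{\R^3}\frac{|\ww(y)|^2}{(r(x)+|x-y|)^4}\d y\le
 \min\big(1,CP_1|\ww|^2(x)\big)\ .
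$$
Both $m$ and $P_1|\ww|$ are bounded by $C(P_1|\ww|^2)^{1/2}$, and by
\eqref{adm}
$$
 \av{\psi|\ww|(P_1|\ww|^2)^{1/2}}\le\av{\psi|\ww|^2}^{1/2}
 \av{(P_1\psi)|\ww|^2}^{1/2}\le\sqrt2\,\av{\psi|\ww|^2}\ .
$$
Hence $\sum_{\rho\ge2}|\av{q_\rho\ww\cdot\nabla\psi}|\le
C(1+|\UU|_\infty)\av{\psi|\ww|^2}$. With \eqref{local} and Young's
inequality, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{monotone}] We take $C_*=C_1+1$. By
\eqref{RLEI}, $\partial_tf\le-\theta g$ in the sense of distributions, where
$$
 g=\div\JJ+\tfrac12|\nabla\ww|^2+\big(|\UU|_\infty^2+C_1R^{-2}\big)|\ww|^2\ ,
$$
and $\JJ$ is integrable in space and time. The functional $\cH_j$ is of
class $C^1$ on $L^1$. By the chain rule, its derivative at $f$ is
$h\mapsto\av{\psi[f]h}$, where $\psi[f]\ge0$ is given by the recursion of
Lemma~\ref{weight}, with scales $R_j,\dots,R_n$ and thresholds
$R_j^{-5/2},\dots,R_n^{-5/2}$. The map $f\mapsto\psi[f]$ is bounded and
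continuous from $L^1$ to $C^1$.

Fix $t$ such that $\ww(t)\in H^1$. The weight $\psi[f(t)]$ is unchanged if
$f(t)$ and all thresholds are multiplied by $R^2/\theta(t)$. After the
rescaling \eqref{scaling}, we are then in the situation of
Lemma~\ref{weight}, with $\rho_i=R_{j+i-1}/R$ and
$$
 \kappa_i=\theta(t)^{-1}R^2R_{j+i-1}^{-5/2}\le R^{-1/4}\rho_i^{-5/2}
 \le10^{-3}\rho_i^{-2}\ .
$$
Lemma~\ref{fluxlemma}, scaled back, shows that $\av{\psi[f(t)]\,g(t)}\ge0$.

Let $f^\varepsilon$ and $(\theta g)^\varepsilon$ be obtained by convolution
in time with a nonnegative mollifier. Then
$$
 \frac{\rm d}{{\rm d}t}\cH_j(f^\varepsilon)=
 \av{\psi[f^\varepsilon]\,\partial_tf^\varepsilon}\le
 -\av{\psi[f^\varepsilon](\theta g)^\varepsilon}\ .
$$
As $\varepsilon\to0$, the right-hand side converges to
$-\theta\av{\psi[f]g}\le0$ in $L^1_{loc}(t_-,t_+)$. Thus $\cH_j(f(t))$ agrees
almost everywhere with a nonincreasing function. The result follows, because
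$f:[t_-,t_+]\to L^1$ is continuous at both endpoints.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounds in the regular region}\label{appB}

We prove Proposition~\ref{absorb}. We need a version of the regularity
criterion of \cite{CKN} in which the pressure does not appear. Such criteria
were introduced by Wolf \cite{Wo}, and the following one is a particular
case of Kwon's result \cite[Theorem~1.4]{Kw}. We write
$Q_\rho=B(x_0,\rho)\times(t_+-\rho^2,t_+)$.

\begin{theorem}[\cite{Kw}]\label{epsreg} There exist absolute constants
$\epsilon_*,C>0$ such that any suitable weak solution in $Q_2$ with
$\|\uu\|_{L^3(Q_2)}\le\epsilon_*$ satisfies
$$
 \|\uu\|_{L^\infty(Q_{1/2})}\le C\big(1+\|\uu\|_{L^\infty_tL^1_x(Q_2)}\big)\ .
$$
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{absorb}] Since
$\partial_t\ww=\Delta\ww-\Pi\div S$, we have $\ww(t_+)=\Pi\div M$, where
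\begin{equation}\label{Mdef}
 M=\e^{(t_+-t_-)\Delta}M_--\int_{t_-}^{t_+}\e^{(t_+-t)\Delta}S(t)\d t\ .
\end{equation}
By the Cauchy-Schwarz inequality and the assumption on $\UU$,
\begin{equation}\label{cM}
 \cM:=P_1\Big(|M_-|+\int_{t_-}^{t_+}|S|\d t\Big)\le
 \cE+2\delta^{-1/4}\cE^{1/2}\ .
\end{equation}
As $\e^{s\Delta}P_1\le CP_1$ for $s\le1$, we also have $P_1|M|\le C\cM$.

\smallskip\noindent{\bf a)} Let $x_0$ be a point where
$\cE(x_0)\le200\delta$. We first show that $\uu$ is bounded in $Q_{1/16}$.
Set $\eta=\eta_0+\delta^{1/2}$ and $I=(t_+-\frac14,t_+)$. On $I$ we have
$|\UU|\le4\eta_0$. By Sobolev's inequality for $\ww$,
$$
 \int_I\Big(\|\uu(t)\|_{L^4(B(x_0,1))}^2+P_1|\uu(t)|^2(x_0)\Big)\d t
 \le C\eta^2\ .
$$
The part of the pressure generated by $\uu\otimes\uu$ in $B(x_0,1)$ is
controlled by the Calder\'on-Zygmund inequality in $L^2$. The gradient of
the other part is bounded by $CP_1|\uu|^2(x_0)$ in $B(x_0,1/2)$. After
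subtracting a function of time, we thus have
$\|p\|_{L^1_tL^2_x(Q_{1/2})}\le C\eta^2$.

We test \eqref{LEI} against $\phi^2$, where $\phi$ is a cutoff function
equal to $1$ on $Q_{1/4}$ and vanishing near the parabolic boundary of
$Q_{1/2}$. The finite quantity
$Y=\|\phi\uu\|_{L^\infty_tL^2_x}+\|\phi\nabla\uu\|_{L^2}$ satisfies
$$
 Y^2\le C\eta^2+CY\,\big\||\uu|^2+2|p|\big\|_{L^1_tL^2_x(Q_{1/2})}
 \le C\eta^2(1+Y)\ .
$$
Hence $Y\le C\eta$, and $\|\uu\|_{L^3(Q_{1/4})}\le C\eta$ by interpolation.
If $\eta_0$ and $\delta_0$ are small enough, Theorem~\ref{epsreg} shows,
after rescaling, that $|\uu|\le C$ in $Q_{1/16}$. By weak continuity, we
also have $|\ww(t_+)|\le C$ in $B(x_0,1/16)$.

\smallskip\noindent{\bf b)} We next estimate $M$ near the same point. By
\eqref{cM}, $\cM(x_0)\le C\delta^{1/4}$. In $Q_{1/16}$ the field $S$ is
bounded and its $L^1$ norm is at most $C\delta^{1/4}$, so that its $L^{10}$
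norm is at most $C\delta^{1/40}$. For $s\le1$, the norm of $\e^{s\Delta}$
from $L^{10}(\R^3)$ to the H\"older space $C^{5/4}(\R^3)$ is at most
$Cs^{-31/40}$, a function which belongs to $L^{10/9}(0,1)$. The contribution
of $S\one_{Q_{1/16}}$ to \eqref{Mdef} is therefore $O(\delta^{1/40})$ in
$C^{5/4}$. In all other contributions, evaluated at $x\in B(x_0,1/32)$, the
heat kernel and its first two derivatives in $x$ are bounded by
$CP_1(x_0-y)$. Thus
\begin{equation}\label{Mreg}
 \|M\|_{C^{5/4}(B(x_0,1/32))}\le C\delta^{1/40}+C\cM(x_0)\le
 C\delta^{1/40}\ .
\end{equation}

\smallskip\noindent{\bf c)} Let $\zeta=\zeta_0(\cE/\delta)$, where
$\zeta_0:[0,\infty)\to[0,1]$ is smooth, equal to $1$ on $[0,100]$, and zero
on $[200,\infty)$. Since $|\nabla\cE|\le2\cE$ and $|\nabla^2\cE|\le C\cE$,
the function $\zeta$ is bounded in $C^2$. We define
$$
 \cc=\Pi\div(\zeta M)\ ,\qquad M_+=(1-\zeta)M\ ,\qquad
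 \ww_+=\Pi\div M_+\ .
$$
By \eqref{Mreg}, $\|\zeta M\|_{C^{5/4}}\le C\delta^{1/40}$. The operator
$\Pi\div$ has order one and its kernel is $O(|x|^{-4})$ away from the origin,
so that it maps $C^{5/4}$ into $L^\infty$. It also maps $L^\infty$ into
$\BMO$. This proves the bound on $\cc$.

Let $O=\{\cE\ge10\delta\}$ and $O'=\{\cE\ge\delta\}$. As $|\nabla\cE|\le2\cE$
and $\e^2<10$, the set $O$ contains the unit neighborhood of the support of
$M_+$, and $O'$ contains that of $O$. Outside $O$ we therefore have
$|\ww_+|\le CP_1|M_+|$. There we also have
$|\ww_+|\le|\ww(t_+)|+|\cc|\le C$ by step a), so that $|\ww_+|^2\le
CP_1|M_+|$. Setting $h=1+|\ww(t_+)|^2+|M|$, we obtain
$$
 |\ww_+|^2+|M_+|\le Ch\one_O+CP_1(h\one_O)\ .
$$
Now $P_1P_1\le2P_1\le CP_1*\one_{B(0,1)}$, and
$\one_{B(0,1)}*(h\one_O)\le C\one_{O'}P_1h$. Hence
$$
 P_1\big(|\ww_+|^2+|M_+|\big)\le CP_1(\one_{O'}P_1h)\ .
$$
Finally, $P_1h\le1+\cE+C\cM\le C\cE/\delta$ on $O'$ by \eqref{cM}. This is
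the desired estimate.
\end{proof}

\end{document}
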